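\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Oil and water aggregation has Gaussian fluctuations exactly up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \emph{oil and water aggregation}, $n$ particles of each of two types start at the origin of $\Z^d$, and a site holding both types fires one of each to independent random neighbors. We determine the fluctuations of the number of firings in every dimension. In terms of the radius $R\asymp n^{1/(d+2)}$ of the aggregate, the standard deviation at a bulk site has order $R^{4-d/2}$ for $d\le3$, order $R^2\sqrt{\log R}$ for $d=4$, and order $R^2$ for $d\ge5$. We identify the limit law, which is Gaussian if and only if $d\le4$. On $\Z$ this confirms the exponent $7/6$ predicted by Candellero, Ganguly, Hoffman and Levine. We also show that the outermost particles on $\Z$ have Gaussian fluctuations of order $n^{1/6}$, and that for $d\ge2$ the boundary of the aggregate lies within a power of $\log n$ of a sphere. The proofs build on the ghost construction of Candellero, Stauffer and Taggi.
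\end{abstract}

\section{Introduction}

The \emph{oil and water} model has two types of particles, \emph{oils} and \emph{waters}, which here live on $\Z^d$. A site carrying both types may \emph{fire}: one oil and one water leave it, and each moves to a uniformly chosen neighbor, independently of the other. We start from $n$ oils and $n$ waters at the origin and continue until no site can fire. The number $u(x)$ of firings at $x$ does not depend on the order of the firings \cite{BL}, and $u$ is called the \emph{odometer}.

Candellero, Ganguly, Hoffman and Levine \cite{CGHL} proved that on $\Z$ the odometer has order $n^{4/3}$, and identified its scaling limit on the assumption that one exists. Among their open questions, they predict that the standard deviation of $u$ in the bulk has order $n^{7/6}$, and they ask for the location of the rightmost particle. They also contrast the model with internal DLA, whose fluctuations are understood in all dimensions. Our subject is the corresponding fluctuation theory for oil and water. The first-order behavior conjectured in \cite{CGHL} enters as an intermediate step.

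Set $\kappa=\sqrt{(2d-1)/(2\pi d)}$ and $\cL=\frac1{2d}\nabla^2$. Let $w$ be the radial function on $\mathbb R^d$ that vanishes for $|x|\ge1$, is comparable to $(1-|x|)^4$ as $|x|\uparrow1$, and solves $\cL w=\kappa\sqrt w$ for $0<|x|<1$ (see Lemma~\ref{lem:profile}). Define $R$ by
\[
n=R^{d+2}\,\kappa\int\sqrt{w(x)}\,dx .
\]
For $d\le3$, let $\cG(y,\cdot)$ be the solution of $\bigl(-\cL+\frac{\kappa}{2\sqrt w}\bigr)\cG(y,\cdot)=\delta_y$ in the unit ball that tends to zero at the unit sphere.

Let $P$ be the transition matrix of simple random walk and, for $d\ge3$, let $g$ be its Green's function. Take independent centered Gaussian fields $\xi^1,\xi^2$ on $\Z^d$ with covariance $I-P^2$, and put
\[
X_x=\kappa+\min(\xi^1_x,\xi^2_x),\qquad \sigma^2=\sum_{x\in\Z^d}\Cov(X_0,X_x).
\]
The field $X$ is centered.

\begin{Theorem}\label{thm:odometer}
Let $|y|<1$, with $y\neq0$ if $d\ge2$. Write $y_R=\lfloor Ry\rfloor$ and $\tilde u(y)=u(y_R)-\E u(y_R)$. The following hold as $n\to\infty$.
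\begin{enumerate}[(i)]
\item If $d\le3$, the finite-dimensional distributions of $R^{d/2-4}\,\tilde u$ converge to those of the centered Gaussian field with covariance $\sigma^2\int\cG(y,x)\cG(y',x)w(x)\,dx$.
\item If $d=4$, then $\tilde u(y)/(R^2\sqrt{\log R})$ converges in law to a centered Gaussian variable with variance $8\sigma^2w(y)/\pi^2$.
\item If $d\ge5$, then $\tilde u(y)/R^2$ converges in law to $\sqrt{w(y)}\sum_xg(x)X_x$, which is not Gaussian.
\end{enumerate}
In each case the variance converges to that of the limit, which is positive.
\end{Theorem}

For $d=1$ all constants are explicit:
\begin{equation}\label{eq:d1}
w(x)=\frac{(1-|x|)_+^4}{72\pi},\qquad R=(18\pi n)^{1/3},\qquad \sigma^2=\frac13-\frac{3-\sqrt3}{2\pi}.
\end{equation}
For instance, $\Var u(0)\sim\sigma^2(18\pi n)^{7/3}/(3564\pi)$. The next two results concern the boundary of the aggregate.

\begin{Theorem}\label{thm:round}
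Let $d\ge2$. For every $K$, with probability $1-O(n^{-K})$, every site with $|x|\le R-(\log n)^{14}$ fires, and no site with $|x|\ge R+(\log n)^{14}$ fires.
\end{Theorem}

\begin{Theorem}\label{thm:ends}
Let $d=1$, and let $r_n$ and $-l_n$ be the final positions of the rightmost and leftmost particles. Then $R^{-1/2}(r_n-R,\,l_n-R)$ converges in law to a centered Gaussian vector with covariance matrix
$\frac{2\pi\sigma^2}{11}\bigl(\begin{smallmatrix}4&1\\1&4\end{smallmatrix}\bigr)$.
\end{Theorem}

We have not optimized the exponent $14$, and we prove no lower bound on the boundary fluctuations for $d\ge2$.

\subsection{Related models}

Oil and water was proposed by Bond and Levine \cite{BL} as an Abelian network with more than one particle type. Candellero, Stauffer and Taggi \cite{CST} showed that, started from independent particle numbers on a transitive graph, it fixates at every density. Their method is our starting point. They add a \emph{ghost} whenever a water falls on a site with equally many oils and waters. Pairs and ghosts together then visit each site, in expectation, as often as random walks would.

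The closest single-type model is internal DLA. Its limit shape was found by Lawler, Bramson and Griffeath \cite{LBG}, whose proof also lets stopped particles walk on. Logarithmic bounds on its boundary are due to Jerison, Levine and Sheffield \cite{JLS1} and to Asselah and Gaudilli\`ere \cite{AG}, and its Gaussian fluctuations were identified in \cite{JLS2}. Comparison of odometers with solutions of elliptic problems was developed by Levine and Peres \cite{LP}. In internal DLA each site keeps exactly one particle. Here a site keeps a random number of particles, of order $\sqrt u$, and this is the main source of noise.

Gaussian limits for the odometer of the divisible sandpile with random masses were obtained in \cite{CHR}. Bou-Rabee and Panagiotis \cite{BP} found that this odometer also changes its behavior at dimension four. That model has deterministic dynamics, so its noise is given in advance. Ours is evaluated at the unknown odometer.

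\subsection{Proof overview}

Counting particles gives $\Delta u=Y_u-n\delta_0$, where $Y_v(x)$ is a function of the instructions used when each site $z$ fires $v(z)$ times. For deterministic $v$ it has mean about $\kappa\sqrt v$. This balance equation and the square-root law come from \cite{CGHL}. The difficulty is that $u$ depends on the instructions, so it might select atypical values of $Y$. We use the ghosts of \cite{CST} in three ways to overcome this.

First, the ghost bound holds from every configuration. One extra particle therefore changes the expected future odometer by at most a Green's function. This bounds the increments of a Doob martingale and makes $u$ concentrated.

Second, $Y$ is a martingale plus a count of ghosts, and that count can only increase. So if $u$ lies between two deterministic functions, weighted sums of $Y_u$ lie essentially between the corresponding sums for those functions. A union bound over a small family of such brackets, as in empirical process theory \cite{VW}, lets us linearize the balance equation.

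Third, a site whose neighbors fire at most $a$ times creates ghosts at rate at least $ca^{-1/2}$. The odometer therefore dies out within distance about $a^{1/4}$, like the dead core of a semilinear equation \cite{Diaz}. Applying this and the concentration estimate in thinner and thinner layers locates the boundary.

\section{Graphical representation and properties}

\paragraph{Notation.}
Throughout, $n$ is large, and
\[
\lambda=(\log R)^2,\qquad N=R^{4-d/2}.
\]
Constants $c,C>0$ depend only on $d$ and on any fixed points $y$ of the unit ball. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(R^{-K})$ for every $K$. These bounds are uniform in the parameters involved, so we may intersect polynomially many such events.

We write $\Delta=P-I$, $\jb x=|x|\vee1$ and $B(r)=\{x\in\Z^d:|x|<r\}$. The outer boundary of $\Lambda\subset\Z^d$ is $\partial\Lambda$, and $\bar\Lambda=\Lambda\cup\partial\Lambda$. On the lattice we put $w_\rho(x)=\rho^4w(\jb x/\rho)$, regarding $w$ as a function of the radius.

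\subsection{Definitions}

For $z\in\Z^d$ and $j\ge1$, the $j$-th \emph{instruction} at $z$ consists of two uniform neighbors $\tau^1_{z,j},\tau^2_{z,j}$ of $z$, all chosen independently. They are the destinations of the oil and the water in the $j$-th firing of $z$. For $v:\Z^d\to\N$ set
\[
I^i_v(x)=\sum_{z\sim x}\#\{j\le v(z):\tau^i_{z,j}=x\},\qquad \xi^i_v=I^i_v-Pv,\qquad D_v=I^1_v-I^2_v,
\]
and
\begin{equation}\label{eq:Y}
Y_v=-\min(\xi^1_v,\xi^2_v)=\tfrac12|D_v|-\tfrac12(\xi^1_v+\xi^2_v).
\end{equation}
After each $z$ has fired $v(z)$ times, the number of oil-water \emph{pairs} at each site is
\begin{equation}\label{eq:pairs}
p_v=n\delta_0+\min(I_v^1,I_v^2)-v=n\delta_0+\Delta v-Y_v .
\end{equation}
A firing is \emph{legal} if its site holds a pair.

Given $\Lambda$ and $b:\partial\Lambda\to\N$, we first force each $z\in\partial\Lambda$ to fire $b(z)$ times, and then make legal firings in $\Lambda$ for as long as possible. The resulting odometer is denoted by $U_{\Lambda,b}$. It equals $b$ on $\partial\Lambda$, and $\Lambda=\Z^d$ gives $u$.

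An \emph{exploration} reveals instructions one at a time, in their natural order at each site, choosing the next site on the basis of what it has seen. Unrevealed instructions remain independent and uniform.

\subsection{Properties}

\begin{Lemma}[Least action principle, \cite{BL}]\label{lem:lap}
If $v=b$ on $\partial\Lambda$ and $p_v\le0$ on $\Lambda$, then $U_{\Lambda,b}\le v$. If the procedure terminates, then $p_{U_{\Lambda,b}}=0$ on $\Lambda$. The same holds for any initial configuration, and the odometer is nondecreasing in that configuration.
\end{Lemma}

\begin{proof}
The number $p_v(x)$ is nondecreasing in $v(z)$ for $z\ne x$, and in the initial configuration. If the current counts satisfy $v'\le v$ and $v'(x)=v(x)$, then $p_{v'}(x)\le p_v(x)\le0$, so $x$ cannot fire. Legal firings keep $p$ nonnegative.
\end{proof}

\begin{Lemma}[Comparison]\label{lem:comp}
Let $\Lambda$ be finite, and suppose that the procedures defining $u$ and $U=U_{\Lambda,b}$ terminate. If $u\ge b$ on $\partial\Lambda$, then $u\ge U$ on $\Lambda$. If $u\le b$ on $\partial\Lambda$, then $u\le U$ on $\Lambda$.
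\end{Lemma}

\begin{proof}
In the first case, the function equal to $u$ on $\Lambda$ and to $b$ on $\partial\Lambda$ has $p\le0$ on $\Lambda$. In the second case, the function equal to $u\wedge U$ on $\Lambda$ and to $u$ elsewhere has $p\le0$ everywhere. Apply Lemma~\ref{lem:lap}.
\end{proof}

\subsection{Green's function and the limit profile}

Let $G_\Lambda$ be the Green's function of simple random walk killed outside $\Lambda$. For $d\le2$, let $g$ be minus the potential kernel, so that $-\Delta g=\delta_0$ in every dimension. For $|x|\le5R$ define
\[
\gamma(x)=\int_{\jb x}^{8R}t^{1-d}\,dt,\qquad q(x)=\sqrt{n\gamma(x)} .
\]
Note that $q\ge cR^2$. We use the following classical facts \cite[Chapters 4 and 6]{LL}.
\begin{enumerate}[(G1)]
\item $g(x)=\Gamma(|x|)+O(|x|^{-d})$, where $\Gamma$ is a radial solution of $-\cL\Gamma=\delta_0$. For $d\ge3$ it is a multiple of $r^{2-d}$, equal to $2/(\pi^2r^2)$ when $d=4$. For $d=1$ we have $g(x)=\Gamma(|x|)=-|x|$.
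\item $G_{B(2R)}(x,z)\le C\gamma(x-z)$.
\item If $\Lambda$ is a ball of radius $s\ge2$, or a layer $\{\rho-s<|x|<\rho+s\}$, then
\[
\sum_xG_\Lambda(x,z)\le Cs^2,\qquad \sum_xG_\Lambda(x,z)^2\le C(s^{4-d}+\log s).
\]
Indeed, the killed walk survives $t$ steps with probability at most $Ce^{-ct/s^2}$, and returns at time $t$ with probability at most $C(t+1)^{-d/2}e^{-ct/s^2}$.
\item If $H$ is harmonic and $|H|\le A$ in the ball of radius $r$ about $x$, then $|H(x)-H(x')|\le CA|x-x'|/r$ for $|x-x'|\le r/2$.
\end{enumerate}

The next lemma is deterministic. Its proof is postponed to the end of the paper.

\begin{Lemma}\label{lem:profile}
The function $w$ exists and is unique, and $\sqrt w$ is integrable. For large $\rho$ and $|x|\ge\rho/4$,
\begin{equation}\label{eq:wrho}
w_\rho(x)\asymp(\rho-|x|)_+^4,\qquad \partial_\rho w_\rho(x)\asymp(\rho-|x|)_+^3,\qquad |\Delta w_\rho(x)-\kappa\sqrt{w_\rho(x)}|\le C.
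\end{equation}
There is a function $W$ on $\Z^d$ such that $W\asymp w_R\asymp q^2$ for $|x|\le3R/4$, and, for $|x|\le3R$,
\begin{equation}\label{eq:W}
|W-w_R|\le\frac{Cn}{\jb x^{d}},\qquad |PW-w_R|\le\frac{Cq^2}{\jb x^{2}},\qquad |\Delta W+n\delta_0-\kappa\sqrt{w_R}|\le\frac{Cq}{\jb x^{2}} .
\end{equation}
If $d=1$, then $W=w_R$ away from the origin.
\end{Lemma}

\section{Ghosts and number of firings}

This section contains the three uses of ghosts described in the overview.

\subsection{The effect of one particle}

Call a site a \emph{hole} if it has equally many oils and waters. When a neighbor of $x$ fires, $x$ gains a pair with probability $1/(2d)$ if it is not a hole, and with probability $1/(2d)^2$ if it is. The difference is the probability that the hole receives a water and no oil, which is when \cite{CST} create a ghost.

It follows that, along any exploration with revealed counts $v_t$, the processes $\xi^i_{v_t}(x)$ are martingales, and
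\begin{equation}\label{eq:sub}
Y_{v_t}(x)\text{ is a submartingale.}
\end{equation}
Its compensator is that of the number of ghosts created at $x$. Its increments are at most $1$ in absolute value, and vanish unless the revealed instruction is at a neighbor of $x$.

For deterministic $v$, the variable $D_v(x)$ is a sum of $2dPv(x)$ independent symmetric steps in $\{-1,0,1\}$, and has variance $(2-1/d)Pv(x)$. By \eqref{eq:Y} and the $L^1$ Berry--Esseen bound,
\begin{equation}\label{eq:mu}
\mu_v(x):=\E Y_v(x)=\kappa\sqrt{Pv(x)}+O(1).
\end{equation}
For deterministic $v,v'$ we have $|Y_v-Y_{v'}|\le\sum_i|\xi^i_v-\xi^i_{v'}|$. Distinct sites that are congruent modulo $3$ have no common neighbor, so their variables are independent. Splitting into these $3^d$ classes, Hoeffding's inequality gives, for deterministic $\phi$ and $\theta\ge1$,
\begin{equation}\label{eq:subg}
\P\Bigl[\Bigl|\sum\phi\,(Y_v-\mu_v-Y_{v'}+\mu_{v'})\Bigr|>\theta\Bigl(\sum\phi^2\,P|v-v'|\Bigr)^{1/2}\Bigr]\le Ce^{-c\theta^2}.
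\end{equation}

The first assertion of the next lemma is the ghost bound of \cite[Section 3.2]{CST}, with boundary data added.

\begin{Lemma}\label{lem:response}
Let $\Lambda$ be finite, start from any configuration with $p(x)$ pairs at $x$, and let $U=U_{\Lambda,b}$. Then $\E U\le\max b+G_\Lambda p$ on $\Lambda$. Adding a particle at $x$ increases $\E U(y)$ by an amount in $[0,G_\Lambda(x,y)]$.
\end{Lemma}

\begin{proof}
Let $v_t$ and $p_t$ be the firing counts and pair numbers after $t$ firings. A firing removes one pair from its site and gives each neighbor at most $1/(2d)$ pairs in conditional mean. Hence $0\le\E p_t\le p+\Delta\E v_t$ on $\Lambda$. The maximum principle bounds $\E v_t$, and we let $t\to\infty$. In particular, the procedure has finite expected length.

By monotonicity, adding a particle has a nonnegative effect, which is no larger than that of adding a pair. With an extra pair at $x$, first perform all the firings of the original system. This leaves exactly one pair in $\Lambda$, at $x$, and the unused instructions are fresh. Now apply the first assertion with $b=0$.
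\end{proof}

Let $h\ge0$ on $\Lambda$, and consider the Doob martingale of $\sum hU$ along the firings. When $z$ fires, the possible outcomes differ only in where two particles are added. By Lemma~\ref{lem:response}, the increment therefore lies in an interval of length $2\max_{x\sim z}G_\Lambda h(x)$ determined by the past. In particular,
\begin{equation}\label{eq:var}
\Var\Bigl(\sum hU\Bigr)\le\sum_z\E U(z)\,\max_{x\sim z}\bigl(G_\Lambda h(x)\bigr)^2 .
\end{equation}

\begin{Proposition}\label{prop:approx}
Let $|\Lambda|\le R^C$ and $U=U_{\Lambda,b}$. Let $M,\psi,F$ be functions on $\bar\Lambda$ with $1\le\psi\le M\le R^C$ and $\E U\le M$, and with $|F-b|\le\psi$ on $\partial\Lambda$. Suppose that, for some function $\hat F\ge0$, the following hold on $\Lambda$:
\begin{enumerate}[(i)]
\item $\lambda^2\sum_zM(z)\max_{x\sim z}G_\Lambda(x,\cdot)^2\le\psi^2$;
\item $|PF-\hat F|\le P\psi$ and $|\Delta F+n\delta_0-\kappa\sqrt{\hat F}|+1\le-\Delta\psi$.
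\end{enumerate}
Then w.o.p.\ $|U-F|\le C\psi$ on $\Lambda$.
\end{Proposition}

\begin{proof}
We first prove concentration. Freedman's inequality \cite{Fr} states the following for a martingale with increments bounded by $A$. The probability that it moves by at least $t$, while its predictable quadratic variation is at most $B$, is at most $2\exp(-t^2/(2B+2At/3))$.

Let $T=\max_\Lambda|U-\E U|/\psi$. By (i), the Doob martingale of $U(y)$ has increments bounded by $2\psi(y)/\lambda$. If $2^k<T\le2^{k+1}$ with $k\ge0$, then $U\le2^{k+2}M$, so its predictable quadratic variation is at most $2^{k+2}\psi(y)^2/\lambda^2$. A union bound over $y$ gives
\[
\P[2^k<T\le2^{k+1}]\le2|\Lambda|e^{-c2^k\lambda}.
\]
Thus $T\le1$ w.o.p., and $\E(|U-\E U|-\psi)_+\le1$ everywhere.

Next we estimate $m=\E U$. Put $v^+=\lceil m+\psi\rceil$ and $v^-=\lfloor(m-\psi)_+\rfloor$. Explore first the instructions used by $U$, and then the remaining ones below $v^+$. By \eqref{eq:sub},
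\[
\E Y_U\le\E Y_{U\vee v^+}\le\mu_{v^+}+C.
\]
Exploring first the instructions below $v^-$, and then those used by $U$, gives $\mu_{v^-}\le\E Y_{U\vee v^-}\le\E Y_U+C$. Since $p_U=0$, equations \eqref{eq:pairs} and \eqref{eq:mu} yield
\[
\kappa\sqrt{(Pm-P\psi)_+}-C_1\le\Delta m+n\delta_0\le\kappa\sqrt{Pm+P\psi}+C_1\qquad\text{on }\Lambda,
\]
where we may take $C_1\ge2$.

Let $f=m-F-C_1\psi$, which is nonpositive on $\partial\Lambda$. By (ii),
\[
\Delta f\ge\kappa\sqrt{(\hat F+Pf)_+}-\kappa\sqrt{\hat F}.
\]
Where $Pf\ge0$, this gives $f\le Pf$. Elsewhere $f=Pf-\Delta f\le-|Pf|+\kappa\sqrt{|Pf|}\le1$. So $(f-1)_+$ is subharmonic, and $f\le1$. The same argument applies to $F-m-C_1\psi$, with $Pm+P\psi$ in place of $\hat F$. Hence $|m-F|\le C\psi$.
\end{proof}

\subsection{Holes stop a small odometer}

\begin{Lemma}\label{lem:dead}
Let $v$ be the odometer of a procedure that makes only legal firings. Let $1\le a\le R^C$, let $r\ge\lambda a^{1/4}$ be an integer, and suppose that $Q=x+[-r,r]^d$ does not contain the origin. Then w.o.p., if $v\le a$ on $Q$, then $v(x)=0$.
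\end{Lemma}

\begin{proof}
Stop the procedure just before the count at some site of $Q$ would exceed $a$, or after $t$ firings if that comes first. Call the resulting counts $v'$, and let $m=\E v'$.

At an interior site of $Q$, the variable $D=D_{v'}$ is a lazy symmetric walk, stopped after at most $2da$ steps. So $\E D^2=(2-1/d)Pm$. Each step increases the conditional fourth moment by at most $C$ times one plus the current square. Since the square is a submartingale, $\E D^4\le Ca\,\E D^2$. By H\"older's inequality, $\E|D|\ge ca^{-1/2}\E D^2$.

As $p_{v'}\ge0$, equations \eqref{eq:Y} and \eqref{eq:pairs} give
\[
\Delta m\ge\tfrac12\E|D|\ge\beta^2Pm,\qquad \beta=ca^{-1/4}<1 .
\]
That is, $m\le(1-\beta^2)Pm$ in the interior of $Q$. The function $\sum_i\cosh(\beta(z_i-x_i))$ of $z$ satisfies the opposite inequality. The maximum principle therefore gives $m(x)\le da/\cosh(\beta r)\le Cae^{-c\lambda}$. Apply Markov's inequality and let $t\to\infty$.
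\end{proof}

\subsection{Bracketing the noise}

Proposition~\ref{prop:global} below shows that the procedure defining $u$ terminates almost surely. The next lemma is used only after that point.

\begin{Lemma}\label{lem:bracket}
Let $\phi\ge0$ be deterministic with finite support, and let $A$ be the set of neighbors of its support. Let $v^-\le v^+$ and $v^0$ be deterministic $\N$-valued functions with $|v^\pm-v^0|\le\Psi$ on $A$. For $\theta\ge1$, the following holds with probability at least $1-Ce^{-c\theta^2}$. If $v^-\le u\le v^+$ on $A$, then
\[
\sum\phi\,(\mu_{v^-}-\mu_{v^0})-\theta\sqrt\Psi\|\phi\|_2\le\sum\phi\,(Y_u-Y_{v^0})\le\sum\phi\,(\mu_{v^+}-\mu_{v^0})+\theta\sqrt\Psi\|\phi\|_2 .
\]
\end{Lemma}

\begin{proof}
We explore in three stages.
\begin{enumerate}[(1)]
\item Reveal the first $v^-(z)$ instructions at each $z\in A$.
\item Run the legal procedure for $u$, revealing further instructions as needed, until it ends or is about to exceed $v^+$ somewhere in $A$.
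\item Reveal what remains of the first $v^+(z)$ instructions at each $z\in A$.
\end{enumerate}
If $v^-\le u\le v^+$ on $A$, the revealed counts on $A$ at the ends of the three stages are $v^-$, $u$ and $v^+$.

During the last two stages, $\sum\phi Y_{v_t}$ is a martingale plus a nondecreasing process, by \eqref{eq:sub}. It moves only when an instruction at some $z\in A$ is revealed. This happens at most $2\Psi$ times for each $z$, and each time it moves by at most $\sum_{x\sim z}\phi(x)$. By Azuma's maximal inequality, the martingale stays within $\frac14\theta\sqrt\Psi\|\phi\|_2$ of its initial value, except with probability $Ce^{-c\theta^2}$. On that event, $\sum\phi Y_u$ lies between $\sum\phi Y_{v^-}$ and $\sum\phi Y_{v^+}$, up to $\frac12\theta\sqrt\Psi\|\phi\|_2$. Finish by applying \eqref{eq:subg} to the pairs $(v^\pm,v^0)$.
\end{proof}

\section{Proof of Theorem \ref{thm:round}}

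We first approximate $u$ on the whole ball, and then improve the approximation in successively thinner layers. Both steps hold for all $d\ge1$. Set
\[
a(s)=\lambda^2(s^{4-d/2}+s^2),\qquad U_0=U_{B(2R),0},\qquad \chi=G_{B(2R)}\bigl(q\jb\cdot^{-2}\bigr).
\]
Summing (G2) gives
\begin{equation}\label{eq:chi}
\chi\le CR^3\quad(d=1),\qquad \chi\le CR^2(\log R)^3\quad(d=2),\qquad \chi\le Cq\quad(d\ge3).
\end{equation}
For $d\ge3$ we also have $\chi+R^2\ge cq$. Indeed, for $|x|\le R$ it suffices to sum over the sites within distance $\jb x/2$ of $x$, and for $|x|>R$ we have $q\le CR^2$.

\begin{Proposition}\label{prop:global}
W.o.p., $u=U_0$, the odometer vanishes for $|x|\ge5R/4$, and
\begin{equation}\label{eq:global}
|u-W|\le C\lambda^2(N+q)\quad\text{on }B(2R).
\end{equation}
Moreover, the procedure defining $u$ terminates almost surely, and $\E\max u^4\le n^C$.
\end{Proposition}

\begin{proof}
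Apply Proposition~\ref{prop:approx} to $U_0$, with $M=Cq^2$, $F=W$ and $\psi=\lambda^2(N+R^2+\chi)$. We have $\E U_0\le M$ by Lemma~\ref{lem:response} and (G2). Also $\psi\le M$, and $|W|\le CR^2\le\psi$ on the boundary.

Condition (i) follows from
\[
\sum_{z}q(z)^2\gamma(z-x)^2\le C\log R\,\bigl(N^2+q(x)^2\bigr),
\]
where $z$ runs over $\overline{B(2R)}$. For $d\le2$ this sum is $O(N^2)$. For $d=3$ it is $O(n\log R)$, and $n\asymp N^2$. For $d\ge4$ it is at most $Cn\sum_z\jb z^{2-d}\jb{z-x}^{4-2d}\le Cn\jb x^{2-d}\log R$.

For (ii), take $\hat F=PW$ on $|x|\le R/2$ and $\hat F=w_R$ elsewhere. On the first region, \eqref{eq:W} and $w_R\asymp q^2$ give $|\sqrt{PW}-\sqrt{w_R}|\le Cq\jb x^{-2}$. On the second, $|PW-w_R|\le CR^2$. Since $-\Delta\psi=\lambda^2q\jb x^{-2}$, condition (ii) follows from \eqref{eq:W}. This proves \eqref{eq:global} for $U_0$.

In particular, $U_0\le Ca(R)$ for $|x|\ge R$. As $\lambda a(R)^{1/4}=o(R)$, Lemma~\ref{lem:dead} shows that w.o.p.\ $U_0=0$ for $|x|\ge5R/4$. Then no particle has left $B(2R)$, so $u=U_0$.

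Finally, $u$ is dominated by the odometer of any $n'\ge n$ pairs. We have just shown that the latter has finite support and is at most $n'^2$, except with probability $O(n'^{-K})$ for every $K$. This gives termination and the moment bound.
\end{proof}

Let $\Lambda(\rho,s)=\{x:\rho-s<|x|<\rho+s\}$, and let $\cB(\rho,s,\delta)$ be the event
\[
w_{\rho-\delta}\le u\le w_{\rho+\delta}\ \text{ on }\partial\Lambda(\rho,s),\qquad u=0\ \text{ for }|x|\ge\rho+s .
\]
Put $s_*=\lambda^7$ if $d\ge2$ and $s_*=\lambda^{13}$ if $d=1$. Then $\lambda a(s)^{1/4}=o(s)$, uniformly in $s\ge s_*$.

\begin{Proposition}\label{prop:layer}
Let $R/2\le\rho\le3R/2$, $s_*\le s\le\rho/2$ and $0\le\delta\le s/8$. W.o.p., the event $\cB(\rho,s,\delta)$ implies both
\begin{equation}\label{eq:layer}
w_{\rho-\delta}-a(s)\le u\le w_{\rho+\delta}+a(s)\qquad\text{for }|x|>\rho-s
\end{equation}
and $\cB\bigl(\rho,s/2,\delta+Ca(s)/s^3\bigr)$. For $d=1$, the same holds with all events restricted to $x>0$.
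\end{Proposition}

\begin{proof}
Let $\Lambda=\Lambda(\rho,s)$, or its right component in the restricted case. Apply Proposition~\ref{prop:approx} with $F=\hat F=w_{\rho+\delta}$ and $b=\lceil F\rceil$, and again with $F=\hat F=w_{\rho-\delta}$ and $b=\lfloor F\rfloor$. In both cases take
\[
M=Cs^4,\qquad \psi=C\lambda s^2(s^{4-d}+\log R)^{1/2}+CG_\Lambda1 .
\]
The hypotheses follow from Lemma~\ref{lem:response}, (G3) and \eqref{eq:wrho}. Since $\psi=o(a(s))$, Lemma~\ref{lem:comp} gives \eqref{eq:layer}.

On the inner boundary of $\Lambda(\rho,s/2)$, we have $\partial_{\rho'}w_{\rho'}\ge cs^3$ whenever $|\rho'-\rho|\le s/4$. There the error $a(s)$ is absorbed by increasing $\delta$ by $Ca(s)/s^3=o(s)$. Also $u\le a(s)$ for $|x|\ge\rho+\delta$, so Lemma~\ref{lem:dead} gives $u=0$ for $|x|\ge\rho+s/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:round}}]
By \eqref{eq:global} and \eqref{eq:W}, w.o.p.\ $u>0$ for $|x|\le R/2$, and $|u-w_R|\le Ca(R)$ for $|x|\ge R/4$. By \eqref{eq:wrho}, the event $\cB(R,R/2,Ca(R)/R^3)$ therefore holds w.o.p. Put $s_k=2^{-k-1}R$. Iterating Proposition~\ref{prop:layer} gives $\cB(R,s_k,\delta_k)$, with
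\begin{equation}\label{eq:delta}
\delta_k\le C\lambda^2\sum_{j\le k}\bigl(s_j^{1-d/2}+s_j^{-1}\bigr),
\end{equation}
for as long as the hypotheses of that proposition hold.

For $d\ge2$ we have $\delta_k\le\lambda^3$, so we may continue up to the first $k$ with $s_k<\lambda^7$. For this $k$, we get $u=0$ for $|x|\ge R+s_k$. For each $j<k$, the lower bound in \eqref{eq:layer} is positive when $s_{j+1}\le R-|x|<s_j$. Hence $u>0$ for $|x|\le R-s_k$. Finally, $\lambda^7\le(\log n)^{14}$.
\end{proof}

We record two further consequences of the iteration. For $d=1$ it continues while $s_k\ge\lambda^3\sqrt R$, so w.o.p.
\begin{equation}\label{eq:outer1}
u=0\qquad\text{for }|x|\ge R+\lambda^3\sqrt R .
\end{equation}
For $d\le3$, combining \eqref{eq:wrho}, \eqref{eq:layer} and \eqref{eq:delta} shows that w.o.p.
\begin{equation}\label{eq:edge}
|u(x)-w_R(x)|\le\lambda^3N\,(t/R)^{5/2}\qquad\text{whenever }t=R-|x|\in[R^{0.9},R/4].
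\end{equation}

\section{Proof of Theorems \ref{thm:odometer} and \ref{thm:ends}}

Put $v^0=\lfloor W_+\rfloor$ and $\zeta=Y_{v^0}-\mu_{v^0}$. We will approximate $u-\E u$ by a linear function of $\zeta$.

The variables $\zeta_x$ are centered and have sub-Gaussian norm at most $C\sqrt{Pv^0(x)}$. Families of them at graph distance at least $3$ are independent. A sum of centered variables with such finite-range dependence is asymptotically normal whenever the sum of their third absolute moments is $o(\Var^{3/2})$ \cite{CS}.

If $x/R\to y$ with $0<|y|<1$, the multivariate central limit theorem shows that $R^{-2}\xi^i_{v^0}(x+\cdot)$ converges in finite-dimensional law to $\sqrt{w(y)}\,\xi^i$. Hence
\begin{equation}\label{eq:local}
-R^{-2}\zeta_{x+\cdot}\ \Longrightarrow\ \sqrt{w(y)}\,X,\qquad\text{with convergence of covariances.}
\end{equation}

The field $Z=\xi^1-\xi^2$ is independent of $\xi^1+\xi^2$, whose covariances sum to zero. So
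\[
\sigma^2=\tfrac14\sum_x\Cov(|Z_0|,|Z_x|).
\]
For standard normal variables with correlation $r$, the covariance of the absolute values is $\frac2\pi(\sqrt{1-r^2}+r\arcsin r-1)\ge0$. Thus $\sigma^2>0$. For $d=1$, $Z_0$ has variance $1$ and its only nonzero correlations are $-1/2$, with $Z_{\pm2}$. This gives the value in \eqref{eq:d1}.

\subsection{Linearization in dimensions at most three}

Let $d\le3$, and set
\[
\alpha=\tfrac1{100},\qquad s=R^{1-\alpha},\qquad \Omega=B(R-s),\qquad V=\frac{\kappa}{2\sqrt{w_R}} .
\]
Let $\cG_R$ be the Green's function of $-\Delta+V$ in $\Omega$, with zero boundary values. Then $0\le\cG_R\le G_\Omega$.

\begin{Proposition}\label{prop:linear}
Let $x_0\in\Omega$. If $d\ge2$, assume that $x_0=y_R$ for a fixed $y\ne0$. Then w.o.p.
\[
\Bigl|u(x_0)-W(x_0)+\sum_x\cG_R(x_0,x)\zeta_x\Bigr|\le NR^{-\alpha/2}.
\]
\end{Proposition}

\begin{proof}
Write $f=u-W$. As $q\le CN$ for $d\le3$, by \eqref{eq:global} there is an integer $\Psi\asymp\lambda^2N$ such that $|f|\le\Psi/4$ w.o.p. On $B(R-s/3)$ we have $v^0\ge cs^4\gg\Psi$. Since $p_u=0$,
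\begin{equation}\label{eq:f}
\Delta f=\zeta+\Xi+e,\qquad\text{where}\quad \Xi=Y_u-Y_{v^0},\quad e=\mu_{v^0}-n\delta_0-\Delta W .
\end{equation}
By \eqref{eq:W} and \eqref{eq:mu}, $|e|\le CR^{2\alpha}q\jb x^{-2}$ for $|x|\le R-s/2$.

\emph{Step 1: continuity of $f$.} Set $\ell=R^{3/4}$, $L=R^{7/8}$ and $\omega=\lceil NR^{-1/20}\rceil$. Let $\mathcal A=\{s\le|x|\le R-s+1\}$. We claim that w.o.p.
\begin{equation}\label{eq:modulus}
|f(x)-f(x')|\le\omega\qquad\text{for }x\in\mathcal A,\ |x-x'|\le d\ell .
\end{equation}
Let $B$ be the ball of radius $L$ about $x$. In $B$ we have $f=H-G_B\Delta f$, with $H$ harmonic and $|H|\le\Psi$. By (G4), $|H(x)-H(x')|\le C\Psi R^{-1/8}$.

Now let $\phi$ be $G_B(x,\cdot)$ or $G_B(x',\cdot)$. By (G3), $\|\phi\|_1\le CL^2$ and $\|\phi\|_2\le CL^{2-d/2}$. On $\bar B$ we have $q^2\le CR^{4+\alpha}$, and on $B$ we have $|e|\le CR^{5\alpha}$. Use \eqref{eq:subg} with $v'=0$, and Lemma~\ref{lem:bracket} with $v^\pm=v^0\pm\Psi$, both with $\theta=\lambda$. Then w.o.p.
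\begin{align*}
\Bigl|\sum\phi\zeta\Bigr|&\le C\lambda R^{2+\alpha/2}L^{2-d/2}\le C\lambda NR^{\alpha/2-1/16},\\
\Bigl|\sum\phi\,\Xi\Bigr|&\le CL^2(1+\Psi/s^2)+\lambda\sqrt\Psi\,CL^{2-d/2}.
\end{align*}
Also $\sum\phi|e|\le R^2$. All these terms are $o(\omega)$, which proves \eqref{eq:modulus}.

\emph{Step 2: a small family of brackets.} Partition $\Z^d$ into cubes of side $\lfloor\ell\rfloor$. Consider all functions $j$ on $\mathcal A$ that are constant on each cube and take integer values in $[-\Psi/2,\Psi/2]$. There are at most $\exp(CR^{d/4}\log R)$ of them. To each we associate the bracket
\[
v^\pm=v^0+j\pm2\omega\ \text{ on }\mathcal A,\qquad v^\pm=v^0\pm\Psi\ \text{ on }B(s).
\]
By \eqref{eq:modulus}, w.o.p.\ one of these brackets contains $u$ on $\bar\Omega$.

Let $\phi=\cG_R(x_0,\cdot)$. Then $\|\phi\|_1\le CR^2$ and $\|\phi\|_2\le CR^{2-d/2}$, and $\phi\le CR^{2-d}$ on $B(s+1)$. With $\theta=\lambda R^{d/8}$, a union bound shows that w.o.p.\ the conclusion of Lemma~\ref{lem:bracket} holds for all these brackets at once.

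Take a bracket that contains $u$. At sites of $\Omega$ with $|x|\ge s+1$, both $Pv^\pm$ and $Pv^0$ are within $C\Psi$ of $w_R\ge cs^4$, and $P(v^\pm-v^0)=f+O(\omega)$. Expanding the square root in \eqref{eq:mu} around $w_R$ gives
\[
\mu_{v^\pm}-\mu_{v^0}=Vf+O\bigl(1+\omega/s^2+\Psi^2/s^6\bigr).
\]
On $B(s+1)$, both $\mu_{v^\pm}-\mu_{v^0}$ and $Vf$ are $O(1+\Psi/R^2)$. Therefore, w.o.p.,
\begin{align*}
\Bigl|\sum\phi\,(\Xi-Vf)\Bigr|&\le CR^2\Bigl(1+\frac\omega{s^2}+\frac{\Psi^2}{s^6}\Bigr)+C\Bigl(\frac sR\Bigr)^d\Psi+C\lambda R^{d/8}\sqrt\Psi\,R^{2-d/2}\\
&\le C\lambda^2NR^{-\alpha}.
\end{align*}

\emph{Step 3: conclusion.} By \eqref{eq:f} and the maximum principle for $-\Delta+V$,
\[
\Bigl|f(x_0)+\sum\phi\zeta\Bigr|\le\Bigl|\sum\phi\,(\Xi-Vf)\Bigr|+\sum\phi|e|+\max_{\partial\Omega}|f| .
\]
The second term is at most $CR^{2\alpha}\chi(x_0)\le NR^{-1/4}$, by \eqref{eq:chi}. The third is at most $\lambda^3NR^{-5\alpha/2}+CR^2$, by \eqref{eq:edge} and \eqref{eq:W}.
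\end{proof}

\subsection{Fluctuations of the odometer}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:odometer}(i)}]
By the moment bound in Proposition~\ref{prop:global}, the error in Proposition~\ref{prop:linear} is also $o(N)$ in $L^2$. So it suffices to study $\sum_x\cG_R(y_R,x)\zeta_x$.

Let $k_R(x)=R^{d-2}\cG_R(y_R,\lfloor Rx\rfloor)$. It is dominated by the rescaled Green's function of $B(R)$. On compact subsets of the open unit ball that avoid $y$, both $k_R$ and its rescaled discrete Laplacian are bounded. The decomposition into a harmonic part and a Green's potential, together with (G3) and (G4), makes the $k_R$ asymptotically equicontinuous there.

Any subsequential limit lies in $L^2$, tends to zero at the unit sphere, and solves $(-\cL+\frac\kappa{2\sqrt w})k=\delta_y$ in the sense of distributions. The potential $\kappa/(2\sqrt w)$ is nonnegative and locally bounded. The difference of two such solutions is therefore continuous by elliptic regularity, and vanishes by the maximum principle. Thus $\cG(y,\cdot)$ is well defined, and $k_R\to\cG(y,\cdot)$ locally uniformly away from $y$.

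Together with \eqref{eq:local}, this gives
\[
N^{-2}\Cov\Bigl(\sum_x\cG_R(y_R,x)\zeta_x,\ \sum_x\cG_R(y'_R,x)\zeta_x\Bigr)\to\sigma^2\int\cG(y,x)\cG(y',x)w(x)\,dx .
\]
Here small neighborhoods of $0$, $y$, $y'$ and the unit sphere contribute little, by (G2) and $\Var\zeta_x\le Cq(x)^2$. The same bounds give $\sum_x\cG_R(y_R,x)^3\,\E|\zeta_x|^3=o(N^3)$. The central limit theorem and the Cram\'er--Wold device finish the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:odometer}(ii) and (iii)}]
Let $d\ge4$. Let $B$ be the ball of radius $\ell=R/\lambda^2$ about $y_R$, let $\phi=G_B(y_R,\cdot)$, and let $h$ be the exit distribution of $B$ from $y_R$. Since $\Delta u=Y_u$ in $B$,
\[
u(y_R)=\sum hu-\sum\phi Y_u .
\]
On $\bar B$ we have $v^0\asymp R^4$ and, w.o.p., $|u-v^0|\le\Psi$ for an integer $\Psi\asymp\lambda^2R^2$. Lemma~\ref{lem:bracket}, with $v^\pm=v^0\pm\Psi$ and $\theta=\lambda$, gives w.o.p.
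\[
\Bigl|\sum\phi\,(Y_u-Y_{v^0})\Bigr|\le C\ell^2\lambda^2+C\lambda^2R\sqrt{\log R}=o(R^2).
\]

By Proposition~\ref{prop:global}, we may replace $u$ by $U_0$ in $\sum hu$, at a negligible cost in $L^2$. We have
\[
G_{B(2R)}h(x)\le g(x-y_R)-G_B(y_R,x)\le C(\ell\vee|x-y_R|)^{2-d}.
\]
So \eqref{eq:var} gives
\[
\Var\Bigl(\sum hU_0\Bigr)\le C\sum_{z\in B(2R)}q(z)^2(\ell\vee|z-y_R|)^{4-2d}.
\]
This is $O(R^4\log\log R)$ for $d=4$ and $o(R^4)$ for $d\ge5$. In both cases $\tilde u(y)=-\sum\phi\zeta$, up to an error that is negligible in $L^2$ on the stated scale.

Now $\phi(y_R+x)=g(x)+O(\ell^{2-d})$ for $|x|<\ell$. For $d=4$, (G1) gives $\sum\phi^2\sim\frac8{\pi^2}\log R$, while $\sum\phi^3$ is bounded. Since $g(x+z)/g(x)\to1$ as $|x|\to\infty$ for fixed $z$, part (ii) follows from \eqref{eq:local} and the central limit theorem.

For $d\ge5$ we have $\sum g^2<\infty$. The terms with $|x-y_R|>K$ then have variance at most $CR^4\sum_{|x|>K}g(x)^2$. So \eqref{eq:local} gives the convergence in (iii), and that of the variance.

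It remains to show that $\sum gX$ is not Gaussian. Suppose it is. As $Z$ is independent of $\xi^1+\xi^2$, Cram\'er's decomposition theorem shows that
\[
F=\sum_xg(x)\bigl(|Z_x|-\E|Z_x|\bigr)
\]
is Gaussian. Its variance $\nu$ is positive, because all the covariances involved are nonnegative. Write $Z$ as a linear function of independent standard normal variables, each affecting finitely many sites. Let $F_k$ be the conditional expectation of $F$ given the first $k$ of them. It is an even, convex, Lipschitz function on $\mathbb R^k$.

By Jensen's inequality, $\E e^{\theta F_k}\le e^{\nu\theta^2/2}$ for all $\theta$. As $F_k$ lies above its tangent planes, letting $\theta\to\infty$ gives $|\nabla F_k|^2\le\nu$ almost everywhere. An even function has no Hermite component of degree one, so $\Var F_k\le\frac12\E|\nabla F_k|^2\le\nu/2$. This contradicts $\Var F_k\to\nu$.
\end{proof}

\subsection{The outermost particles}

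\begin{proof}[\textbf{Proof of Theorem \ref{thm:ends}}]
For $d=1$ the potential is $3/(1-|x|)^2$, and a direct check gives
\[
\cG(y,x)=\tfrac13\,\varphi(x\wedge y)\,\varphi(-(x\vee y)),\qquad
\varphi(x)=\begin{cases}(1+x)^3,&x\le0,\\ \frac65(1-x)^{-2}-\frac15(1-x)^3,&x\ge0.\end{cases}
\]
Let $x_0=\lfloor R-R^{1-\alpha/8}\rfloor$, $t=R-x_0$ and $K(x)=R\,\cG(x_0/R,x/R)$. Then $K(x)\le2(R-|x|)$. On $\bar\Omega$ the piecewise third derivative of $K$ is $O(R/s^3)$, so $(-\Delta+V)K=\delta_{x_0}+O(R/s^3)$ on $\Omega$. By the maximum principle, $|\cG_R(x_0,\cdot)-K|\le Cs$.

Replacing $\cG_R$ by $K$ in Proposition~\ref{prop:linear} therefore costs $O(sR^{5/2})$ in $L^2$. The sites $x>x_0$ contribute $O(t^{7/2})$ in $L^2$. These two errors, and the error $NR^{-\alpha/2}$, are all $o(t^3\sqrt R)$. Hence
\[
u(x_0)-w_R(x_0)=-\frac{t^3}{3R^2}\sum_{x\in\Omega,\ x\le x_0}\varphi(x/R)\zeta_x+o_\P(t^3\sqrt R).
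\]
Define the random radius $\rho=x_0+(72\pi u(x_0))^{1/4}$, so that $w_\rho(x_0)=u(x_0)$. Then
\begin{equation}\label{eq:rho}
\frac{\rho-R}{\sqrt R}=-6\pi R^{-5/2}\sum_{x\in\Omega,\ x\le x_0}\varphi(x/R)\zeta_x+o_\P(1).
\end{equation}

We next show that $r_n=\rho+o_\P(\sqrt R)$. Let $\rho_0$ be an integer nearest to $\rho$. With probability tending to one, $|\rho_0-R|\le t/4$. In that case, by \eqref{eq:outer1}, the event $\cB(\rho_0,\rho_0-x_0,1)$ holds on the half-line $x>0$. There are at most $R$ such values of $\rho_0$, so a union bound lets us iterate Proposition~\ref{prop:layer} from this event.

As in \eqref{eq:delta}, the shifts remain $O(\lambda^2\sqrt t)$, and we stop at a width $s'\asymp\lambda^3\sqrt t=o(\sqrt R)$. This gives $r_n\le\rho_0+s'+1$. For $x_1=\lceil\rho_0-s'/2\rceil$, it also gives
\[
u(x_1)\ge cs'^4,\qquad \sum_{z\ge x_1}u(z)\le Cs'^5 .
\]
For fixed $x_1>0$, consider the sum of $(z-x_1)_+$ over the positions $z$ of the oils. It equals half the number of firings at $x_1$, plus a martingale with bounded increments that moves only when a site $z\ge x_1$ fires. By Azuma's inequality and a union bound over $\rho_0$, its final value is at least $cs'^4-\lambda s'^{5/2}>0$ with probability tending to one. So $r_n>x_1$, as required.

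By symmetry, the same argument applies to $l_n$, with $\varphi(-x)$ in place of $\varphi(x)$. The function $\varphi\sqrt w$ is bounded, so \eqref{eq:local} and the central limit theorem apply jointly to the two sums \eqref{eq:rho}. The limiting covariances are $36\pi^2\sigma^2/(72\pi)$ times
\[
\int_{-1}^1\varphi(x)^2(1-|x|)^4\,dx=\frac{16}{11}\qquad\text{and}\qquad\int_{-1}^1\varphi(x)\varphi(-x)(1-|x|)^4\,dx=\frac4{11}.\qedhere
\]
\end{proof}

We close with the deferred deterministic lemma.

\begin{proof}[Proof of Lemma \ref{lem:profile}]
The radial equation, with $w(1)=w'(1)=0$, is equivalent to
\[
w(r)=\int_r^1t^{1-d}J(t)\,dt,\qquad J(t)=2d\kappa\int_t^1z^{d-1}\sqrt{w(z)}\,dz .
\]
Fix $r_0>0$. The right side defines a map on the continuous functions on $[r_0,1)$ that are comparable to $(1-r)^4$. This map is monotone and homogeneous of degree $1/2$, hence a contraction for the complete metric $\sup|\log(w/\tilde w)|$. This gives existence and uniqueness on $(0,1)$.

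For $z\ge r$ we have $w(z)\le J(r)\int_z^1t^{1-d}dt$. Substituting this gives $J(r)\le C\sqrt{J(r)}$. So $J$ is bounded, $\sqrt w$ is integrable, and $\cL w=\kappa\sqrt w-(n/R^{d+2})\delta_0$. Also $w(r)\asymp\int_r^8t^{1-d}dt$ for $r\le3/4$, which says that $w_R\asymp q^2$ for $|x|\le3R/4$.

For $1/5\le r\le1$ we have $-w'\asymp(1-r)^3$ and $|w''|\le C(1-r)^2$. So $(\sqrt w)'$ is Lipschitz on $r\ge1/5$, also across $r=1$. By the equation, $w'''$ is Lipschitz there. Scaling and Taylor's formula give \eqref{eq:wrho}. For $r\le3/4$ we have $|w^{(k)}|\le Cwr^{-k}$, and hence $|(\sqrt w)^{(k)}|\le C\sqrt w\,r^{-k}$, for $k=1,2$.

Let $H(r)=R^4w(r/R)-n\Gamma(r)$. It satisfies
\[
H'(r)=2d\kappa\,r^{1-d}\int_0^rz^{d-1}R^2\sqrt{w(z/R)}\,dz .
\]
Regarding $q$ as a function of the radius, the preceding bounds give $|H^{(k)}(r)|\le Cq(r)r^{2-k}$ for $1\le k\le4$ and almost every $r\in[1,4R]$. Define
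\[
W(x)=ng(x)+H(\jb x).
\]
The first bound in \eqref{eq:W}, and the statement for $d=1$, follow from (G1). The third bound follows from Taylor's formula for $|x|\ge3$, and from the bound on $H'$ for $|x|<3$. The second follows from the other two, since $PW=W+\Delta W$ and $n\jb x^{-d}+q\le Cq^2\jb x^{-2}$.

The first bound in \eqref{eq:W} also gives $W\asymp q^2$ for $K\le|x|\le3R/4$, if $K$ is a large constant. For $|x|<K$ and $d\le2$ it does so as well, because $n=o(q^2)$ there. For $|x|<K$ and $d\ge3$, we have $ng\asymp n\asymp q^2$, while $|H(\jb x)|\le CR^4+C\sqrt n\,R^2=o(n)$.
\end{proof}

\end{document}
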